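\documentclass[11pt,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[a4paper,margin=27mm]{geometry}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newcommand{\Z}{\mathbb Z}
\newcommand{\R}{\mathbb R}
\newcommand{\PP}{\mathbb P}
\newcommand{\bP}{\mathbf P}
\newcommand{\bE}{\mathbf E}
\newcommand{\cS}{\mathcal S}
\newcommand{\cZ}{\mathcal Z}
\newcommand{\cH}{\mathcal H}
\newcommand{\cX}{\mathcal X}
\newcommand{\cI}{\mathcal I}
\newcommand{\cT}{\mathcal T}
\newcommand{\cO}{\mathcal O}
\newcommand{\cU}{\mathcal U}
\newcommand{\cV}{\mathcal V}
\newcommand{\cK}{\mathcal K}
\newcommand{\sF}{\mathsf F}
\newcommand{\sV}{\mathsf V}
\newcommand{\ad}{\operatorname{ad}}
\newcommand{\dd}{\,\mathrm d}
\newcommand{\ip}[2]{\langle #1,#2\rangle}

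\title[Mixing of the projective process]{Sharp Unique Ergodicity and Exponential Mixing in Total Variation for the Projective Process of the 2D Navier--Stokes Equation}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We study the projective process of the linearised two dimensional Navier--Stokes equation with additive diagonal noise. If the sine and cosine of each wave vector are forced together, this process is uniquely ergodic if and only if the forced wave vectors generate $\Z^2$ and have at least two lengths. The viscosity is arbitrary, and no lower bound on the amplitudes is needed. If moreover the amplitudes decay at a Gevrey rate, or are bounded below by a power law, the law converges exponentially fast in total variation, uniformly in the initial direction. This covers forcing on four real modes, as well as the nondegenerate noises for which uniqueness was known.

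Compactness is obtained from a randomised control, whose effect is transferred to typical noise paths by Cartan's lemma. Exact coupling is obtained from a pathwise observability inequality.
\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

The top Lyapunov exponent of a randomly stirred fluid measures the growth of infinitesimal perturbations. The Furstenberg--Khasminskii formula expresses it through a stationary law of the projective process, the pair formed by the flow and the direction of the perturbation. This formula underlies the proof of chaos for Galerkin truncations in \cite{BPS}. For the full equation the directions form a noncompact space and receive no direct forcing, so even the existence of a stationary law is in question. The flow itself is well understood. Hairer and Mattingly \cite{HM} proved that it is uniquely ergodic whenever the forced wave vectors generate $\Z^2$ and have two different lengths.

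The projective process has required much more noise. Hairer, Punshon-Smith, Rosati and Yi \cite{HPRY} constructed a stationary law when every mode is forced with a power law amplitude, and conjectured a spectral gap. Lian, Liu and Lu \cite{LLL} proved unique ergodicity under two sided power law bounds. Punshon-Smith and Rosati \cite{PSR} obtained uniqueness independently, treated passive scalars as well, and showed that every initial direction attains the top exponent. These theorems give no rate, and \cite{PSR} points out that the Lyapunov structure behind them is not known for degenerate noise. Unique ergodicity for particular forces and noises also enters the proof of positivity in \cite{SA}. For scalars carried by a velocity that is white in time, finitely many modes are known to give a finite exponent; see \cite{St} and its references.

We improve the theorem of \cite{LLL} in its hypothesis and in its conclusion. Theorem~\ref{thm:A} shows that the condition of \cite{HM} is the exact criterion for unique ergodicity of the projective process. Theorem~\ref{thm:B} gives exponential convergence in total variation, both for the noise of \cite{LLL} and for finitely many forced modes. For irregular amplitudes, with neither a Gevrey upper bound nor a power law lower bound, we prove weak convergence but obtain no rate.

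The first difficulty is that the direction may stay at very high frequency, where a degenerate noise does not couple it directly to low modes. We construct a randomised control in four forced modes that lowers the frequency quickly. This control is far too expensive for Girsanov's theorem. However, it oscillates so fast that the solution is holomorphic in its amplitude on a fixed disc. Cartan's lemma then carries a lower bound on the tangent vector from the controlled path to typical paths.

The second difficulty is to make two trajectories meet. Near one accessible state we observe the adjoint solution up to frequency $\Lambda$ at cost $\exp(C\Lambda\log\Lambda)$. Dissipation at rate $\Lambda^2$ beats this cost, so couplings on shrinking time intervals close the gap in finite time. This is the strategy of Lebeau and Robbiano \cite{LR}; see \cite{LX} for the relation between observability and smoothing of Markov semigroups. For smooth noise the estimate uses Lie brackets of length proportional to $\Lambda$. Chaos expansions of fixed order were used for projective processes in \cite{HPRY,HS}.

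Several other ingredients are adapted from earlier work. Oscillating controls and saturation come from \cite{AS,GHM}, and the pathwise quadratic variation argument from \cite{MP}. The diagonal commutators of Section~\ref{sec:dense} appear in \cite{BPS}. The paired matrix units and the steering inside the first shell are ideas of \cite{LLL}. Contraction from compactness and dense range is used in \cite{KNS,LLL}, and analyticity in the noise is used qualitatively in \cite{KNS,PSR}.

\section{Preliminaries and main results}

Let $H^s$ be the Sobolev space of real mean zero functions on $(\R/2\pi\Z)^2$, with normalised measure. Put $A=-\Delta$, $\|f\|_s=\|A^{s/2}f\|_{L^2}$, $H=H^0$ and $\|\cdot\|=\|\cdot\|_0$. We complexify when convenient and extend $\ip{\cdot}{\cdot}$ bilinearly. Write $e_j=e^{\mathrm ij\cdot x}$, and let $\Pi_{\le\Lambda}$ be the projection onto $|j|\le\Lambda$. With $K=\nabla^\perp A^{-1}$, set
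\[
B(f,g)=Kf\cdot\nabla g,\qquad H_fg=\cS(f,g)=-B(f,g)-B(g,f),\qquad L_f=-\nu A+H_f .
\]
For $H_m=H_{e_m}$ one has
\begin{equation}\label{eq:c}
H_me_j=c_m(j)e_{j+m},\qquad c_m(j)=\det(m,j)\bigl(|m|^{-2}-|j|^{-2}\bigr).
\end{equation}
Fix $\nu>0$. The vorticity equation and its linearisation are
\begin{equation}\label{eq:sns}
\mathrm dw=\bigl(-\nu Aw-B(w,w)\bigr)\dd t+Q\dd W,\qquad \dot\rho=L_w\rho .
\end{equation}
Here $W$ is a cylindrical Wiener process on $H$, and $Q$ is diagonal in the real Fourier basis with entries $q_k^{\cos},q_k^{\sin}$. Throughout we assume
\[
\sum_{k,\iota}|k|^8|q_k^\iota|^2<\infty .
\]
Let $\cZ=\{\pm k:q_k^{\cos}q_k^{\sin}\ne0\}$. We use two conditions.
\begin{itemize}
\item[(H)] $\cZ$ generates $\Z^2$ and contains two vectors of different lengths.
\item[(H$_0$)] $\cZ$ contains two nonparallel vectors of different lengths.
\end{itemize}
Condition (H$_0$) fails exactly when $\cZ$ lies on a line through the origin or a circle centred there. Hence (H) implies (H$_0$). An example of (H) is $\cZ=\{\pm(1,0),\pm(1,1)\}$.

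The projective process $z_t=(w_t,[\rho_t])$ lives on $\mathsf X=H\times\PP(H)$. We use the metric $\|w-w'\|+\min_\pm\|\pi\pm\pi'\|$, where $\pi,\pi'$ are unit representatives, and denote the semigroup by $P_t$.

\begin{theorem}\label{thm:A}
Under {\rm(H)}, the projective process has exactly one invariant probability measure $\widehat\mu$, and $P_t(z,\cdot)\to\widehat\mu$ weakly for every $z\in\mathsf X$.

Conversely, suppose that $q_k^{\cos}$ and $q_k^{\sin}$ vanish for the same $k$, and that {\rm(H)} fails. Then there are at least two invariant probability measures.
\end{theorem}

\begin{theorem}\label{thm:B}
Assume {\rm(H)} and one of the following:
\begin{itemize}
\item[\rm(S)] $|q_k^\iota|\le Ce^{-|k|^\theta}$ for some $\theta\in(0,1]$ and all $k,\iota$;
\item[\rm(P)] $|q_k^\iota|\ge|k|^{-\varkappa}$ for some $\varkappa$, all sufficiently large $|k|$ and both $\iota$.
\end{itemize}
Then there are $C,\gamma>0$ such that
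\[
\bigl\|P_t((w,[\rho]),\cdot)-\widehat\mu\bigr\|_{\rm TV}\le C(1+\|w\|^2)e^{-\gamma t}
\qquad\text{for all }t\ge0,\ (w,[\rho])\in\mathsf X .
\]
\end{theorem}

Finitely many forced modes satisfy (S). The hypothesis of \cite{LLL}, namely $|q_k^\iota|\asymp|k|^{-a/2}$ with $a>14$, implies (H) and (P). In that case the process enters the smaller state space of \cite{LLL} immediately, so both theorems apply there.

The uniformity in $[\rho]$ comes from a bound on the Dirichlet quotient $N(\rho)=\|\rho\|_1^2/\|\rho\|^2$.

\begin{theorem}\label{thm:reset}
Under {\rm(H$_0$)}, for each $p\ge1$ there is $C_p$ such that $\bE N(\rho_1)^p\le C_p(1+\|w_0\|)^{C_p}$ for all $w_0\in H$ and all $\rho_0\in H\setminus\{0\}$.
\end{theorem}

\begin{corollary}\label{cor:FK}
Assume {\rm(H)} and write $\rho_t=U_t\rho_0$. For every $w_0\in H$ and $\rho_0\ne0$, almost surely,
\[
\lim_{t\to\infty}\frac{\log\|\rho_t\|}t=\lim_{t\to\infty}\frac{\log\|U_t\|}t
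=\int\bigl(-\nu\|\pi\|_1^2+\ip w{B(\pi,\pi)}\bigr)\,\widehat\mu(\mathrm dw,\mathrm d[\pi])>-\infty .
\]
\end{corollary}

\subsection{Standard estimates}
The bounds
\[
\|B(f,g)\|\le C\|f\|_1\|g\|_1,\qquad \|B(f,g)\|_{-1}+\|B(g,f)\|_{-1}\le C\|f\|_1\|g\|
\]
show that a solution of $\dot\rho=L_w\rho+F$, with $w$ real or complex, satisfies
\begin{equation}\label{eq:energy}
\sup_{[0,T]}\|\rho\|^2+\int_0^T\|\rho\|_1^2\le Ce^{C\int_0^T\|w\|_1^2}\Bigl(\|\rho_0\|^2+\int_0^T\|F\|_{-1}^2\Bigr).
\end{equation}
The path $\zeta=QW$ lies in $\Omega_T=C_0([0,T];H^4)$. Its law $\bP$ has Cameron--Martin space $(\cH_T,|\cdot|)$, and its support is the closure of $\cH_T$. Subtracting $\zeta$ from $w$ solves \eqref{eq:sns} for every $\zeta\in\Omega_T$ and $X=(w,\rho)\in H\times H$. We write $X_T=\Phi_T(X_0,\zeta)$. By the implicit function theorem and \eqref{eq:energy}, $\Phi_T$ is real analytic, and its first two derivatives are bounded on bounded sets, uniformly in $T\le1$. Parabolic smoothing makes $D_X\Phi_T$ compact.

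Almost surely $w,\rho\in C((0,\infty);H^4)$, and for $p\ge1$
\begin{equation}\label{eq:moments}
\begin{gathered}
\bE(1+\|w_t\|^2)^p\le e^{-\nu t}(1+\|w_0\|^2)^p+C_p,\\
\sup_{t\ge1/2}\bE\|w_t\|_1^p\le C_p(1+\|w_0\|)^{C_p};
\end{gathered}
\end{equation}
see \cite[Section 2.4]{KS}.

Put $\pi=\rho/\|\rho\|$ and $V=\|(A-N)\pi\|^2$. If $\dot\rho=-\nu A\rho+\|\rho\|g$, then
\begin{equation}\label{eq:pi}
\dot\pi=-\nu(A-N)\pi+g-\ip g\pi\pi,\qquad \dot N=-2\nu V+2\ip{(A-N)\pi}g .
\end{equation}
For \eqref{eq:sns} this gives
\begin{equation}\label{eq:N}
\dot N\le C\|w\|_1^2N,\qquad
\tfrac\nu2N-C\|w\|_1^2\le-\tfrac{\mathrm d}{\mathrm dt}\log\|\rho\|\le2\nu N+C\|w\|_1^2 .
\end{equation}
Hence $\rho_t\ne0$ for all $t$, which is the classical proof of backward uniqueness. In particular $P_t$ is Feller.

\section{A uniform reset of the projective direction}

This section proves Theorem~\ref{thm:reset} by halving the frequency repeatedly. For a large integer $M$, put $R=M^{1/100000}$ and $T=R^{-3}$. All $o(1)$ terms refer to $M\to\infty$.

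\begin{proposition}\label{prop:step}
Assume {\rm(H$_0$)}. There is $c>0$ such that, for all large $M$, the conditions $\|w_0\|_1\le R^{1/2}$ and $N(\rho_0)\le M^2$ imply $\bP\{N(\rho_T)>M^2/4\}\le e^{-cR}$.
\end{proposition}

\begin{proof}[Proof of Theorem~\ref{thm:reset}]
Let $R_j,T_j$ correspond to $M=2^j$. For large $J$, the times $t_J=1$ and $t_j=t_{j-1}-T_j$, $j>J$, lie in $[1/2,1]$. On this interval $N(\rho_t)$ is almost surely bounded. So if $N(\rho_1)>4^J$, some $j>J$ satisfies $N(\rho_{t_j})\le4^j$ and $N(\rho_{t_{j-1}})>4^{j-1}$. By the Markov property and \eqref{eq:moments}, for every $p$,
\[
\bP\{N(\rho_1)>4^J\}\le\sum_{j>J}\bigl(e^{-cR_j}+\bP\{\|w_{t_j}\|_1>R_j^{1/2}\}\bigr)\le C_p(1+\|w_0\|)^{C_p}4^{-pJ}.\qedhere
\]
\end{proof}

\subsection{The control and its complexification}
Normalise $\|\rho_0\|=1$. Take $k,k'$ as in (H$_0$). The vectors $l_\pm=k\pm k'$ are neither parallel nor perpendicular. We shall create short shear pulses in these two modes. Put
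\[
\delta=T/(5M),\qquad\delta'=R^{-26}\delta,\qquad a=R^{13}/M,\qquad\omega=M^{200}.
\]
Divide $[0,T]$ into cycles $J_n=[5n\delta,5(n+1)\delta]$, $0\le n<M$. Fix $0\le\chi\in C_c^\infty(0,1)$ with integral one. For independent symmetric signs $\varsigma_{n,\pm}$, independent of $\zeta$, define
\[
h_\pm(t)=\frac a{\delta'}\sum_n\varsigma_{n,\pm}\,\chi\Bigl(\frac{t-(5n+2\mp1)\delta}{\delta'}\Bigr),\qquad h=\sum_\pm h_\pm\cos(l_\pm\cdot x).
\]
The pulses have disjoint supports, so $B(h,h)=0$. Also $|h_\pm|\le CR^{42}$, $|\dot h_\pm|\le CR^{71}M$ and $|\ddot h_\pm|\le CR^{100}M^2$. The actual control is
\begin{align*}
f_t={}&\sqrt M\,(1\wedge t/\delta)\cos(k\cdot x+\omega t)\\
&+\frac2{c_k(k')\sqrt M}\bigl(\dot h_+\cos(k'\cdot x-\omega t)-\dot h_-\cos(k'\cdot x+\omega t)\bigr).
\end{align*}
It belongs to $\cH_T$, with $|f|\le M^{202}$ and $\sup_t\|f_t\|\le M^{2/3}$. By \eqref{eq:c},
\[
\cS\bigl(\cos(k\cdot x+\theta),\cos(k'\cdot x+\theta')\bigr)
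=\tfrac12c_k(k')\bigl(\cos(l_+\cdot x+\theta+\theta')-\cos(l_-\cdot x+\theta-\theta')\bigr).
\]
Hence each of $f$, $\dot h+B(f,f)$ and $\cS(f,h)$ is a sum of boundedly many terms $b(t)e^{\mathrm ir\omega t}e_m$, with $r\in\{\pm1,\pm2\}$, $m$ bounded, $|b|\le M^2$ and $|\dot b|\le M^3$. Their primitives in time are therefore $O(M^{-197})$.

Call the signs \emph{balanced} if $\sup_t|\int_0^th_\pm|\le M^{-1/3}$. By Doob's inequality this has probability $1-o(1)$. Let $\cX$ be the space of continuous complex $H^1$ valued paths on $[0,T]$ with finite norm $\sup\|v\|_1+[v]_{1/3}$, where $[\cdot]_s$ is the H\"older seminorm in $H$. Call $\zeta$ \emph{tame} if
\[
Z_t=e^{-\nu tA}w_0+\int_0^te^{-\nu(t-s)A}\dd\zeta_s
\]
satisfies $\|Z\|_\cX\le R$. By Fernique's theorem this fails with probability at most $e^{-cR^2}$.

Although the control is large, it barely changes the rest of the vorticity, even when its amplitude is complex.

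\begin{lemma}\label{lem:holo}
For tame $\zeta$ and balanced signs there is a holomorphic map $\lambda\mapsto v^\lambda\in\cX$ on $|\lambda|<13$, with $\|v^\lambda\|_\cX\le2R$, such that for real $\lambda$ the solution driven by $\zeta+\lambda f$ is $w^\lambda=v^\lambda+\lambda f+\lambda^2h$. The associated $\rho_T^\lambda$ is holomorphic, and $\|\rho^\lambda_T\|\le\exp(M^{3/2})$.
\end{lemma}

\begin{proof}
Let $\cI F(t)=\int_0^te^{-\nu(t-s)A}F_s\dd s$. The equation for $v^\lambda$ is
\begin{equation}\label{eq:fix}
v=Z+\cI\bigl(-B(v,v)+\cS(\lambda f+\lambda^2h,v)+r^\lambda\bigr),
\end{equation}
where
\[
r^\lambda=-\nu A(\lambda f+\lambda^2h)-\lambda^2(\dot h+B(f,f))+\lambda^3\cS(f,h).
\]
Suppose that $\sup\|F\|\le F_1$ and $\sup_t\|\int_0^tF\|_{-1}\le F_0\le F_1$. Heat estimates give $\sup\|\cI F\|_{3/2}+[\cI F]_{5/6}\le CF_1$ and $\|\cI F\|_\cX\le CT^{1/2}F_1$. Integration by parts gives $\sup\|\cI F\|_{-3}\le CF_0$. Interpolating in space with exponent $1/9$, and then in time with exponent $3/5$, we get
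\[
\|\cI F\|_\cX\le CF_1(F_0/F_1)^{1/15}.
\]
Applied term by term, this shows $\|\cI r^\lambda\|_\cX=o(1)$.

Next let $p$ be $f$ or $h$, with $\sup\|p\|\le p_1$ and $\sup\|\int_0^tp\|\le p_0\le p_1$. Freezing $v$ on intervals of length $s=(p_0/p_1)^{3/4}$ gives
\[
\Bigl\|\int_0^t\cS(p,v)\Bigr\|_{-1}\le C(p_0/s+p_1s^{1/3})\|v\|_\cX .
\]
Hence $\|\cI\cS(p,v)\|_\cX\le Cp_1(p_0/p_1)^{1/60}\|v\|_\cX$. The factor is $o(1)$ for $(p_1,p_0)=(M,CM^{-197})$ and for $(p_1,p_0)=(CR^{42},CM^{-1/3})$.

Since $T^{1/2}R=o(1)$, the right side of \eqref{eq:fix} is a contraction of the ball of radius $2R$, holomorphic in $\lambda$. Finally $\int_0^T\|w^\lambda\|_1^2\le CM^{4/3}$, so \eqref{eq:energy} gives the claims on $\rho^\lambda_T$.
\end{proof}

\subsection{Descent along the controlled path}
By \eqref{eq:pi}, the quotient $N$ falls quickly unless the spectrum of $\pi$ lies in a thin annulus. The two shears prevent this concentration, while the random signs cancel their direct effect on $N$.

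\begin{lemma}\label{lem:descent}
For every tame $\zeta$, with probability at least $1/2$ the signs are balanced and $\log\|\rho_T^1\|\ge-CM^2R^{-4}$.
\end{lemma}

\begin{proof}
\emph{Removing the fast oscillation.}
Write $\rho=\rho^1$ and $v=v^1$. For all signs define
\[
E_t=H_{\int_0^tf}\,\Pi_{\le M^5},\qquad\tilde\rho=(1-E)\rho .
\]
Then $\|E\|_{H\to H^2}\le CM^{-182}$. Let $\cT_\pm=|l_\pm|^{-2}\sin(l_\pm\cdot x)\,l_\pm^\perp\cdot\nabla$ and $\cT=-Kh\cdot\nabla=\sum h_\pm\cT_\pm$. These operators are skew adjoint, and $\partial_t\tilde\rho=-\nu A\tilde\rho+\cT\tilde\rho+\|\tilde\rho\|g$ with
\[
\|\tilde\rho\|g=H_v\tilde\rho-B(\tilde\rho,h)+H_f\Pi_{>M^5}\rho+L_{v+h}E\rho-EL_{v+h+f}\rho .
\]
In this proof $\pi,N,V$ refer to $\tilde\rho$. Put $N_*=M^2/R$, $\bar N=N+N_*$ and $y=V/\bar N$. For balanced signs, and as long as $N\le2M^2$,
\[
\|g\|\le CR\sqrt N+CR^{42}+M^{-3}\|A\pi\|\le\sqrt{\bar N}\,(CR+M^{-3}\sqrt y),
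\]
because $\|A\pi\|\le\sqrt V+N$. Let $\Theta_\pm=\ip{[A,\cT_\pm]\pi}\pi/\bar N$. The commutator is symmetric and of second order, so $|\Theta_\pm|\le C$. From \eqref{eq:pi},
\begin{gather}
-3\nu y-CR^2\le\tfrac{\mathrm d}{\mathrm dt}\log\bar N-\textstyle\sum_\pm h_\pm\Theta_\pm\le-\nu y+CR^2,\label{eq:logN}\\
\|\dot\pi-\cT\pi\|\le C\sqrt{\bar N}\,(\sqrt y+R).\label{eq:drift}
\end{gather}

\emph{The direct effect of the pulses.}
The operators $[[A,\cT_\pm],\cT]$ also have second order. With \eqref{eq:logN} and \eqref{eq:drift}, this gives
\[
|\dot\Theta_\pm|\le C(\|h\|+y+M\sqrt y+MR).
\]
In $\int h_\pm\Theta_\pm$ over one pulse, replace $\Theta_\pm$ by its value at the start of the pulse. The error is at most
\[
a\int|\dot\Theta_\pm|\le\frac\nu2\int y+C(a^2+a^2M^2\delta'+aMR\delta')\le\frac\nu2\int y+C\delta ,
\]
with integrals over the pulse. The frozen value depends only on earlier signs and is always bounded. Thus the frozen terms sum to a martingale $m_n$ with variance at most $Ca^2M=o(1)$. With probability $1-o(1)$, the signs are balanced and $\max|m_n|\le1/10$. We work on this event.

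The increment of $\log\bar N$ over $J_n$ is at most
\begin{equation}\label{eq:cycle}
-\frac\nu2\int_{J_n}y+CR^2\delta+m_{n+1}-m_n .
\end{equation}
Inside one cycle, $\log\bar N$ rises by at most $C(R^2\delta+a)=o(1)$. Since $R^2T=o(1)$, the bound $N<2M^2$ persists on $[0,T]$.

\emph{Each cycle dissipates.}
We claim that $\int_{J_n}y\ge R^4\delta$ whenever $N\ge N_*$ at the start of $J_n$. Suppose not. By \eqref{eq:logN}, $N$ varies by a factor $1+o(1)$ on $J_n$. Choose times $t_+,t_0,t_-$ in the first, third and last fifths of $J_n$ at which $y\le R^4$. Let $\pi_i,N_i$ be the values at $t_i$, and let $\mathsf P_i$ project onto the annulus $\bigl||j|^2-N_i\bigr|\le R^3\sqrt{N_0}$. Chebyshev's inequality and \eqref{eq:drift} give
\[
\|(1-\mathsf P_i)\pi_i\|\le C/R,\qquad\|\pi_\pm-\mathsf U_\pm\pi_0\|\le CMR^2\delta\le C/R,
\]
where $\mathsf U_\pm$ is $e^{a\cT_\pm}$ or its inverse.

Let $\Pi^\pm$ project onto the frequencies with
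\[
c\le\frac{|\det(l_\pm,j)|}{|l_\pm|\sqrt{N_0}}\le1-c .
\]
No direction is parallel or perpendicular to $l_+$ and also parallel or perpendicular to $l_-$. Hence, for small $c$, these two sets cover the annulus of $\mathsf P_0$.

The operator $\mathsf U_\pm$ preserves each line $j+\Z l_\pm$. There it is multiplication by $e^{\mathrm is\sin(l_\pm\cdot x)}$, with $|s|=a|\det(l_\pm,j)|/|l_\pm|^2$. On the lines selected by $\Pi^\pm$ we have $|s|\ge R^{12}$, so van der Corput's lemma bounds all matrix entries by $C|s|^{-1/3}\le CR^{-4}$. These lines cross the annuli transversally, each in at most $CR^3$ lattice points. Therefore $\|\mathsf P_\pm\mathsf U_\pm\Pi^\pm\mathsf P_0\|\le C/R$. Since $\Pi^\pm$ commutes with the unitary operator $\mathsf U_\pm$,
\[
\|\Pi^\pm\pi_0\|\le\|\mathsf P_\pm\mathsf U_\pm\Pi^\pm\mathsf P_0\|+\|(1-\mathsf P_0)\pi_0\|+\|(1-\mathsf P_\pm)\mathsf U_\pm\pi_0\|\le C/R .
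\]
This contradicts $\|\pi_0\|=1$ and proves the claim.

Sum \eqref{eq:cycle} from the last cycle that starts with $N<N_*$, or from time zero if there is none. We obtain $N(t)\le C(N_*+M^2e^{-cR^4t})$, and so $\int_0^TN\le CM^2R^{-4}$. As $N(\rho)\le2N(\tilde\rho)$ and $\int_0^T\|w^1\|_1^2\le CM^{4/3}$, the lemma follows from \eqref{eq:N}.
\end{proof}

\subsection{From the controlled path to typical paths}
We use the following consequence of Cartan's minimum modulus theorem \cite[Chapter I, Theorem 11]{Le}. If $F$ is holomorphic on $|\lambda|<13$, with $|F|\le e^L$ and $|F(1)|\ge e^{-L}$ for some $L>0$, then
\begin{equation}\label{eq:cartan}
\operatorname{Leb}\{s\in[-1,1]:|F(s)|\le e^{-uL}\}\le Ce^{-cu},\qquad u>0,
\end{equation}
with absolute constants.

\begin{proof}[Proof of Proposition~\ref{prop:step}]
Let $L=CM^2R^{-4}$ be as in Lemma~\ref{lem:descent}. For tame $\zeta$, Lemma~\ref{lem:holo} at $\lambda=0$ gives $\int_0^T\|w\|_1^2=o(1)$. If also $N(\rho_T)>M^2/4$, then \eqref{eq:N} forces $N\ge M^2/8$ on $[0,T]$, and hence $\|\rho_T\|\le e^{-cRL}$.

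For balanced signs, let $\mathcal B$ be the set of tame $\zeta$ such that $\|\rho_T(\zeta)\|\le e^{-cRL}$ and $\|\rho_T(\zeta+f)\|\ge e^{-L}$. By Lemma~\ref{lem:descent} and Fubini's theorem, it suffices to bound $\bP(\mathcal B)$ uniformly in the signs.

Given $\zeta\in\mathcal B$, apply \eqref{eq:cartan} to $F(\lambda)=\ip{\rho_T^\lambda}{\rho_T^1}/\|\rho_T^1\|$. The set of $s\in[-1,1]$ with $\zeta+sf\in\mathcal B$ has measure at most $Ce^{-c'R}$. So $\mathcal B$ meets each unit parameter interval of each line parallel to $f$ in a set of at most this measure. On such a line, the conditional law of the parameter is Gaussian with variance $|f|^{-2}$. Thus $\bP(\mathcal B)\le C(1+|f|)e^{-c'R}$. This suffices, since $|f|$ is polynomial in $R$.
\end{proof}

\section{Accessibility}

From now on we assume (H), unless stated otherwise. This section shows that every state can be steered close to
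\[
z_*=(0,[\phi]),\qquad\phi=\sqrt2\cos x_1 .
\]
Fix a finite symmetric $\cZ_0\subset\cZ$ that satisfies (H). A \emph{move} is a step $j\to j+k$ with $k\in\cZ_0$ and $c_k(j)\ne0$. We need a quantitative form of \cite[Proposition 4.4]{HM}.

\begin{lemma}\label{lem:moves}
{\rm(i)} If $k\in\cZ_0$ is not parallel to $j$, then, possibly after replacing $k$ by $-k$, all steps $j+nk\to j+(n-1)k$ with $n\ge1$ are moves.

{\rm(ii)} Every $m\ne0$ is reached from $\cZ_0$ by at least one and at most $C|m|$ moves.
\end{lemma}

\begin{proof}
Two points of length $|k|$ on $j+\Z k$ are less than $2|k|$ apart. So they cannot lie on opposite sides of $j$, which gives (i).

Take nonparallel $k,k'\in\cZ_0$ with $|k|>|k'|$ and $k\cdot k'\ge0$. The moves $k\to k+k'\to k+2k'\to\cdots$ go to infinity. For large $j$ and $l\in\cZ_0$, the step $j\to j+l$ is a move unless $j\parallel l$. In that case use $j\to j+l'\to j+l'+l\to j+l$, with $l'\in\cZ_0$ not parallel to $l$. Since $\cZ_0$ generates $\Z^2$, neighbouring points outside a large square are joined by boundedly many moves. This proves (ii) outside the square, and (i) handles the remaining points.
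\end{proof}

The next lemma allows us to prescribe the vorticity at will.

\begin{lemma}\label{lem:support}
For $t>0$ and every real trigonometric polynomial $f$, the point $(0,e^{tL_f}\rho_0)$ belongs to the support of the law of $X_t$.
\end{lemma}

\begin{proof}
Write $X\rightsquigarrow X'$ if $\Phi_{t_n}(X,g_n)\to X'$ for some $t_n\to0$ and $g_n\in\cH_{t_n}$. This relation is transitive and closed in $X'$. Let $\mathcal R$ consist of all $f\in H$ such that $X\rightsquigarrow X+(sf,0)$ for every $X$ and every real $s$. It is a closed subspace, and it suffices to test smooth $X$ because a short free run smooths the state. Linear control paths show that $\mathcal R$ contains the modes of $\cZ$.

Let $f\in\mathcal R$ be a trigonometric polynomial. Run the free equation for time $t$ from $X+(t^{-1/2}f,0)$, and put $v=w-t^{-1/2}f$. Then
\[
\dot v=-\nu Av-B(v,v)+t^{-1/2}(H_fv-\nu Af)-t^{-1}B(f,f),\qquad\dot\rho=L_v\rho+t^{-1/2}H_f\rho .
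\]
Since $|\ip{H_fv}v_{H^2}|\le C\|v\|_2^2$, the pair $(v,\rho)$ is bounded in $H^2$ on $[0,t]$, uniformly for small $t$. Integrating the equations gives $X\rightsquigarrow X-(B(f,f),0)$. Apply this to $f=sf_1+f_2$, where $f_1,f_2\in\mathcal R$ are single real modes. It follows that $\cS(f_1,f_2)\in\mathcal R$. By Lemma~\ref{lem:moves}, $\mathcal R=H$.

Now jump to $w=f$, run freely for time $t/n$, and repeat this $n$ times. Then jump to $w=0$. By \eqref{eq:energy}, the tangent vector tends to $e^{tL_f}\rho_0$ as $n\to\infty$. The jumps can be approximated by controls of arbitrarily short duration. To make the total time exactly $t$, start from a slightly smaller time and finish with a short free run.
\end{proof}

The $j$th Fourier coefficient of $\partial_\epsilon e^{tL_{\epsilon f}}\rho$ at $\epsilon=0$, for $f=e_{j-n}$, is a positive multiple of $c_{j-n}(n)\hat\rho(n)$. Consequently
\begin{equation}\label{eq:seed}
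c_{j-n}(n)\hat\rho(n)\ne0\quad\Longrightarrow\quad(e^{tL_f}\rho)^{\wedge}(j)\ne0\ \text{ for some real mode }f .
\end{equation}

\begin{proposition}\label{prop:access}
For every open ball $U$ centred at $z_*$ and every compact $\cK\subset\mathsf X$, there is an integer $n$ with $\inf_{z\in\cK}P_n(z,U)>0$.
\end{proposition}

\begin{proof}
Let $\Sigma$ be the norm closure of the scalar multiples of finite products of operators $e^{L_f}$. This semigroup contains $\Pi=\Pi_{\le1}=\lim_ne^{\nu n}e^{nL_0}$. If $\hat\rho(n)\ne0$ and $j$ is a unit lattice vector not parallel to $n$, then $c_{j-n}(n)\ne0$. By \eqref{eq:seed}, some element of $\Sigma$ maps $\rho$ to a nonzero vector of $\Pi H$.

With $G_f=\Pi H_f\Pi$, Duhamel's formula gives $e^\nu\Pi e^{L_{f/n}}\Pi=\Pi+G_f/n+O(n^{-2})$. Hence $e^{G_f}\Pi\in\Sigma$. Let $f$ range over the four dimensional shell $|m|^2=2$. Then $G_f$ is skew, because $B(\psi,\psi)=0$ on $\Pi H$. By \eqref{eq:c}, it exchanges the planes $\operatorname{span}(\cos x_r,\sin x_r)$, $r=1,2$, and it determines $f$. Counting dimensions, we obtain every skew map that exchanges these planes. So we may rotate in any plane spanned by one vector from each. Two such rotations bring a given vector of $\Pi H$ to the line $[\phi]$.

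By Lemma~\ref{lem:support}, the open sets $\{z:P_n(z,U)>0\}$ cover $\mathsf X$. They increase with $n$, because $(w,[\rho])\in U$ implies $(0,[e^{L_0}\rho])\in U$. Compactness and lower semicontinuity finish the proof.
\end{proof}

\section{The joint Malliavin derivative under degenerate noise}\label{sec:dense}

This section proves that the derivative of the endpoint with respect to the noise has dense range. Adjoint solutions $\xi=(\alpha,\beta)$ on $[0,T]$ satisfy
\[
-\dot\alpha=L_w^*\alpha+H_\rho^*\beta,\qquad-\dot\beta=L_w^*\beta ,
\]
and
\begin{equation}\label{eq:dual}
\Bigl\langle D\Phi_T(X_0,\zeta)\Bigl(\eta,\int_0^\cdot Qg\Bigr),\xi_T\Bigr\rangle=\ip\eta{\xi_0}+\int_0^T\ip{g_t}{Q\alpha_t}\dd t .
\end{equation}
If $X$ is bounded in $H^4$ on $[t,T]$, energy estimates give $\|\xi_t\|_4\le C(T-t)^{-2}\|\xi_T\|$. Backward uniqueness holds for $\xi$ by the argument of \eqref{eq:N}.

\subsection{Propagation through brackets}
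Since $\xi$ anticipates the noise, we need a pathwise statement.

\begin{lemma}\label{lem:rough}
There is an integrable random variable $\Gamma\ge1+\|\zeta\|_{C^{1/3}([0,1];H^4)}$ with the following property. Let $I\subset[0,1]$ be an interval, and let $b\in C^1(I)$ and $\ell\in C^1(I;H^{-4})$ have norms at most one. If $\dot u=b+\ell(\zeta)$ and $\sup_I|u|\le\eta\le1$, then
\[
\sup_I\bigl(|\dot u|+\|Q\ell\|\bigr)\le C\Gamma|I|^{-1}\eta^{1/28}.
\]
\end{lemma}

\begin{proof}
Cut each dyadic interval of length $\epsilon$ into $m=\lceil\epsilon^{-2/3}\rceil$ equal pieces, with increments $\Delta_i\zeta$. Let $e$ be the distance in $H^4\otimes H^4$ from $\epsilon^{-1}\sum_i\Delta_i\zeta\otimes\Delta_i\zeta$ to its mean. All $L^p$ norms of $e$ are $O(\epsilon^{1/3})$. Hence the supremum of $\epsilon^{-2/7}e$ over all dyadic intervals is integrable. Add it to $1+\|\zeta\|_{C^{1/3}}$ to define $\Gamma$.

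We may assume that all functions are real and that $0<\eta^{1/4}\le|I|/3$. Choose a dyadic $\epsilon\in(\eta^{1/4}/2,\eta^{1/4}]$. Difference quotients with step $\epsilon^3$ give $|\dot u|\le C\Gamma\epsilon$. On a dyadic interval $[t,t+\epsilon]\subset I$ it follows that $|\ell_t(\Delta_i\zeta)|\le C\Gamma\epsilon$. Therefore
\[
\|Q\ell_t\|^2\le\epsilon^{-1}m(C\Gamma\epsilon)^2+\Gamma\epsilon^{2/7}\le C\Gamma^2\epsilon^{2/7}.
\]
Every point of $I$ lies within $2\epsilon$ of such a $t$.
\end{proof}

A \emph{weighted shift of order $r$} is an operator $Se_n=s(n)e_{n+m}$ with $|s(n)|\le C|n|^r$. Put $F_S=\ip\beta{S\rho}$. On an interval where $X$ and $\xi$ are continuous in $H^4$, the paths $w-\zeta$, $\rho$ and $\xi$ are $C^1$ in $H^2$. After multiplication by a constant, Lemma~\ref{lem:rough} therefore applies to
\begin{align}
u&=\ip\alpha{e_m},&\dot u&=-\ip\alpha{L_we_m}-F_{H_m},&\ell(h)&=-\ip\alpha{H_he_m},\label{eq:b1}\\
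u&=\ip\beta{e_m},&\dot u&=-\ip\beta{L_we_m},&\ell(h)&=-\ip\beta{H_he_m},\label{eq:b2}\\
u&=F_S,&\dot u&=F_{[S,L_w]},&\ell(h)&=F_{[S,H_h]},\label{eq:b3}
\end{align}
where $S$ has order at most two. In particular, identical vanishing of the coefficients of $\alpha$, or of $\beta$, propagates along moves.

\subsection{Paired matrix units}
For $k\ne0$ the operator $D=[H_k,H_{-k}]$ is diagonal. Its entries are $d(\pm k)=0$ and otherwise
\[
d(n)=\det(k,n)^2\bigl(|k|^{-2}-|n|^{-2}\bigr)\bigl(|n-k|^{-2}-|n+k|^{-2}\bigr).
\]
The function $d$ is odd and $O(1/|n|)$. The separation argument of \cite{LLL} uses these operators for all $k$. A single one is enough if we discard some frequencies. Say that a property holds for \emph{generic} $i\in\Z^2$ if it holds outside the zero set of a nonzero polynomial. Let $E_{i,j}$ map $e_j$ to $e_i$ and annihilate the other modes.

\begin{lemma}\label{lem:units}
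Suppose that $d(j)\ne0$. For generic $i$, the operator
\[
\mathsf R_i=c_{i-j}(j)E_{i,j}+c_{i-j}(-i)E_{-j,-i}
\]
is a limit, in the operator norms of $H$ and $H^1$, of operators $p(\ad_D)H_{i-j}$, where $p$ is a polynomial with $p(0)=0$.
\end{lemma}

\begin{proof}
Put $m=i-j$. The map $\ad_D$ multiplies the weight at $n$ by $\gamma(n)=d(n+m)-d(n)$. This function is invariant under $n\mapsto-n-m$, which exchanges $j$ and $-i$. For large $i$ we have $\gamma(j)\ne0$.

Suppose that $\gamma(n)=\gamma(j)$. By the symmetry, we may assume $|n+m|\ge|m|/2$. Then $d(n)=d(j)+O(1/|i|)$. Nonzero values of $d$ are isolated and have finite multiplicity. So for large $i$ the point $n$ lies in the finite set $\{d=d(j)\}$, and $d(i+n-j)=d(i)$. For $n\ne j$ this fails for generic $i$, since a nonzero rational function that vanishes at infinity is not periodic.

Thus $\gamma$ takes the value $\gamma(j)$ only at $j$ and $-i$. This value is isolated in the compact closure of the range of $\gamma$. On that set, approximate $\gamma(j)^{-1}\mathbf 1_{\{\gamma(j)\}}$ uniformly by polynomials $\tilde p$, and take $p(x)=x\tilde p(x)$. Since $\gamma c_m$ is bounded, the weights converge uniformly to those of $\mathsf R_i$.
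\end{proof}

We can now eliminate every annihilator. The two units of a pair are separated by using that $\rho$ and $\beta$ are real.

\begin{proposition}\label{prop:dense}
For every $X_0$ with $\rho_0\ne0$, the space $D_\zeta\Phi_1(X_0,\zeta)\cH_1$ is almost surely dense in $H\times H$.
\end{proposition}

\begin{proof}
Take $k\in\cZ$ and $n$ with $\hat\rho_0(n)\ne0$. Choose $j$ with $d(j)c_{j-n}(n)\ne0$. The analytic function $\psi(\zeta)=\hat\rho_{1/2}(j)$ is nonzero somewhere on the support of $\bP$, by \eqref{eq:seed} and Lemma~\ref{lem:support}. For $g\in\cH_1$, the set $\{\psi(\zeta)=0\ne\psi(\zeta+g)\}$ meets each line parallel to $g$ in a countable set, so it is null. Letting $g$ run through a countable dense set shows that $\psi\ne0$ almost surely. Choose an interval $I\Subset(0,1)$ on which $\hat\rho_t(j)\ne0$.

Let $\xi_1$ annihilate the range. By \eqref{eq:dual}, $Q\alpha=0$. Then \eqref{eq:b1} and Lemma~\ref{lem:moves} give $\alpha=0$ on $I$, and hence $F_{H_m}=0$ for all $m$. If $S$ has order one and $F_S=0$, two applications of \eqref{eq:b3} and Jacobi's identity give $F_{[D,S]}=0$. The operator $[D,S]$ again has order one. By Lemma~\ref{lem:units}, $F_{\mathsf R_i}=F_{\mathsf R_{-i}}=0$ for generic $i$.

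Put $x_\pm=|i\mp j|^{-2}$, $u=|j|^{-2}$ and $v=|i|^{-2}$. Taking moduli in these two relations gives
\[
|x_\pm-u|\,|\hat\rho(j)\hat\beta(i)|=|x_\pm-v|\,|\hat\rho(i)\hat\beta(j)| .
\]
This system is nonsingular unless one of the two expressions
\[
(x_+-u)(x_--v)\mp(x_--u)(x_+-v)
\]
vanishes. The difference equals $(x_+-x_-)(u-v)$. The sum equals $2(x_+-u)(x_+-v)\ne0$ when $i\perp j$. So both are nonzero rational functions of $i$, and $\hat\beta(i)=0$ on $I$ for generic $i$.

Suppose that $\ip\beta{e_m}\not\equiv0$ on $I$ for some $m$. Apply \eqref{eq:b2} and Lemma~\ref{lem:moves}(i) in two nonparallel directions. The same then holds along lattice half lines lying in infinitely many parallel lines, which no algebraic curve contains. Hence $\xi=0$ on $I$, and $\xi_1=0$ by backward uniqueness.
\end{proof}

\section{Observability near the prepared state}

This section makes the density quantitative near $X_*=(0,\phi)$, under (S) or (P). The first step is an approximate right inverse whose error is uniform over all frequencies.

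Take $j=(1,0)$. Define $D$ by a vector $k$ with both coordinates nonzero, so that $d(j)\ne0$. Under (P), choose $k\in\cZ$ and let $m_0$ be a threshold for the lower bound. Under (S), put $m_0=1$.

\begin{lemma}\label{lem:inverse}
There are $r_0>0$, four frequencies $i$, and bounded operators $S_i=p_i(\ad_D)H_{i-j}$ with the following property. For every $\Lambda$ and every unit vector $f\in\Pi_{\le\Lambda}H$, there are $h_i$ with spectrum in $m_0\le|m|\le\Lambda+C$ and $\|h_i\|_1\le C$ such that $S=2\operatorname{Re}\sum_i[H_{h_i},S_i]$ satisfies
\[
\|Sw\|+\|S\rho-f\|\le\tfrac18\qquad\text{whenever }\|(w,\rho)-X_*\|_1\le r_0 .
\]
\end{lemma}

\begin{proof}
Choose $\pm i_1,\pm i_2$ generic and of length greater than $m_0+2$, with $i_1,i_2$ nonparallel and all coordinates nonzero. Write $f=2\operatorname{Re}f^+$, where $f^+$ has spectrum in a half lattice that does not contain $j$. To each $n$ in this half lattice assign one of the four vectors, $i=i(n)$, such that $n\cdot i\le0$ and $|\det(n,i)|\ge c|n|$. Then $|n-i|^2\ge|i|^2+1$, and so $|c_{n-i}(i)|\ge c'|n|$.

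We claim that $[H_{n-i},\mathsf R_i]\sqrt2\phi=\gamma_ne_n$ with $|\gamma_n|\ge c''|n|$. The spectrum of $H_{n-i}\phi$ meets $\{j,-i\}$ only when $n=-j$. So $\gamma_n=c_{i-j}(j)c_{n-i}(i)$ for $n\ne-j$. In the remaining case, \eqref{eq:c} gives
\begin{align*}
\gamma_{-j}&=c_{i-j}(j)c_{-i-j}(i)-c_{-i-j}(j)c_{i-j}(-i)\\
&=\det(i,j)^2\bigl(|i-j|^{-2}-|i+j|^{-2}\bigr)\bigl(1-|i|^{-2}\bigr)\ne0 .
\end{align*}
Put $h_i=\sqrt2\sum_{i(n)=i}\hat f^+(n)\gamma_n^{-1}e_{n-i}$. Then $\|h_i\|_1\le C$ and $\sum_i[H_{h_i},\mathsf R_i]\phi=f^+$. The operators $H_{h_i}:H^1\to H$ are bounded uniformly in $f$ and $\Lambda$. It remains to choose $S_i$ close to $\mathsf R_i$ by Lemma~\ref{lem:units}, and then $r_0$ small.
\end{proof}

Under (S) put $\|X\|_{(\sigma)}=\|e^{\sigma A^{\theta/2}}X\|_4$. Under (P) put $\|X\|_{(\sigma)}=\|X\|_4$. Let
\[
\cU=\{X:\|X-X_*\|_{(1/2)}\le r_0\}.
\]
These are algebra norms, and $Q$ is Hilbert--Schmidt for $\|\cdot\|_{(1/2)}$. The mild equation is therefore locally well posed in this norm. In particular, for $X_0=X_*$,
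\begin{equation}\label{eq:stay}
\bP\{X_s\in\cU\text{ for all }s\le t\}\to1\qquad\text{as }t\downarrow0 .
\end{equation}

\begin{proposition}\label{prop:obs}
There is $C_1$ such that the following holds for all large integers $n$, with $\tau=n^{-1/2}$, and all $X_0\in\cU$. Outside an event of probability at most $C/n$, either $X$ leaves $\cU$ before time $\tau$, or every adjoint solution on $[0,\tau]$ satisfies
\[
\|\xi_0\|\le n^{C_1n}\cO+n^{-n}\|\xi_\tau\|,\qquad\cO=\|Q\alpha\|_{L^2(0,\tau;H)} .
\]
\end{proposition}

\subsection{Independence of iterated integrals}
Under (S) we shall recover high order Taylor coefficients from the observation. The next lemma bounds the cost of doing so.

Fix an integer $\kappa$, and let $W^1,\dots,W^d$ be independent Brownian motions with $d\le n^\kappa$. Index the monomials $1$, $W^r$ and $W^rW^{r'}$, $r<r'$, by letters $a$, and call them $u_a$. For words $I$ define
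\[
\mathcal J_\emptyset=1,\qquad\mathcal J_{aI}(t)=\int_0^tu_a\mathcal J_I .
\]
For $c=(c_I)_{|I|\le n}$, put $p_c=\sum c_I\mathcal J_I$ and $|c|=\max|c_I|$.

\begin{lemma}\label{lem:poly}
There is $C=C(\kappa)$ such that the following holds for large $n$ and every subspace $\mathcal E$ of coefficient vectors with $\dim\mathcal E\le n^\kappa$. With probability at least $1-e^{-n}$, one has $\max_r\sup_{[0,1]}|W^r|\le n$ and
\[
\|p_c\|_{L^2(0,1)}\ge n^{-Cn}|c|\qquad\text{for all }c\in\mathcal E .
\]
\end{lemma}

\begin{proof}
\emph{Mean square bound.}
Let $\mathcal P$ be the span of the iterated It\^o integrals of $(t,W)$ of length at most $N=3n+2$. For $p\in\mathcal P$, write $\mathrm dp=\partial_0p\dd t+\sum\partial_rp\dd W^r$ and $|p|_b=\sup_{t\le b}\|p_t\|_{L^2(\bP)}$. Given $\mathcal F_t$, the conditional expectations of $p_{t+s}$ and of $p_{t+s}(W^r_{t+s}-W^r_t)$ are polynomials in $s$ of degree at most $N$. Their derivatives at $s=0$ are $\partial_0p_t$ and $\partial_rp_t$. Markov's inequality for polynomials gives
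\[
|\partial_rp|_{b-\epsilon}\le2N^2\epsilon^{-1}|p|_b,\qquad0\le r\le d .
\]
Also, multiplication by $W_t^r$ has norm at most $2\sqrt{N+1}$ on Wiener chaoses of order at most $N$.

The processes $p^J=\sum_Ic_{JI}\mathcal J_I$ belong to $\mathcal P$ and have no martingale part. They satisfy $p^J(0)=c_J$ and $\partial_0p^J=\sum_au_ap^{Ja}$. Applying $\partial_r\partial_{r'}$ to this sum isolates the quadratic letters. Applying $\partial_r$ and subtracting then gives the linear letters, and a last subtraction gives the constant letter. With $\epsilon=1/(3n)$ we obtain $|p^{Ja}|_{b-1/n}\le n^C|p^J|_b$. Hence $|c|\le n^{Cn}|p_c|_1$. Since $\bE p_c(t)^2$ is a nonnegative polynomial of degree at most $2N$, it follows that
\[
\bE\|p_c\|^2_{L^2(0,1)}\ge n^{-Cn}|c|^2 .
\]

\emph{Small ball bound.}
The Carbery--Wright inequality \cite[Theorem 8]{CW} states that a nonzero polynomial $\Xi$ of degree at most $m$ in Gaussian variables satisfies $\bP\{|\Xi|\le\eta\bE|\Xi|\}\le Cm\eta^{1/m}$, with an absolute constant. It extends to finite sums of chaoses by approximation. With $\Xi=\|p_c\|_{L^2(0,1)}^2$ and $m=4n$, it gives
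\begin{equation}\label{eq:half}
\bP\{\|p_c\|_{L^2(0,1)}<n^{-Cn}|c|\}\le1/2 .
\end{equation}

\emph{Uniformity.}
Divide $[0,1]$ into $m=n^{\kappa+2}$ intervals with left endpoints $t_i$. Then $p_c(t_i+s/m)=p_{c'}(s)$, where the right side is built from the rescaled increment $W'$ and $c'$ is $\mathcal F_{t_i}$ measurable.

If all $|W^r|\le n$ up to time $t_i$, then $|c|\le n^{Cn}|c'|$. Indeed, $(p^J)$ solves a nilpotent linear system with coefficients of norm at most $n^C$, so $|c|\le n^{Cn}\max_J|p^J(t_i)|$. Moreover, $c'$ is obtained from $(p^J(t_i))$ by applying in each letter the matrix that expresses $m^{-1}u_a(W_{t_i}+m^{-1/2}W')$ through the $u_b(W')$. Its inverse has norm at most $n^C$.

Applying \eqref{eq:half} successively, we see that for fixed $c$ the probability that all $|W^r|\le n$ and $\|p_c\|_{L^2}<n^{-C'n}|c|$ is at most $2^{-m}$. When all $|W^r|\le n$, the map $c\mapsto p_c$ has norm at most $n^{Cn}$. So it suffices to test a net of the unit sphere of $\mathcal E$ with $\exp(Cn^{\kappa+1}\log n)$ points. A union bound and the Gaussian tail of $W$ finish the proof.
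\end{proof}

\subsection{Proof of Proposition~\ref{prop:obs}}
Assume that $X$ stays in $\cU$, and normalise $\|\xi_\tau\|=1$. We have
\begin{equation}\label{eq:adjenergy}
-\tfrac{\mathrm d}{\mathrm dt}\|\xi\|^2\le-\nu\|\xi\|_1^2+C\|\xi\|^2,\qquad\|\dot\xi\|_{-2}\le C\|\xi\| .
\end{equation}
Thus $\xi$ is bounded, and we may assume $\cO\le1$. It suffices to prove, with $\Lambda=cn$ and on a grid of mesh at most $n^{-3}$ in $[0,\tau/2]$, that
\begin{equation}\label{eq:cone}
\|\Pi_{\le\Lambda}\xi_t\|\le\tfrac18\|\xi_t\|+e,\qquad e=n^{Cn}\cO+n^{-2n}.
\end{equation}
Indeed, comparison with the preceding grid point through \eqref{eq:adjenergy} extends \eqref{eq:cone} to all $t\le\tau/2$, with $1/2$ in place of $1/8$. Then $\|\xi\|_1^2\ge\Lambda^2(\|\xi\|^2/2-2e^2)$, and \eqref{eq:adjenergy} yields
\[
\|\xi_0\|^2\le C\exp(-\nu\Lambda^2\tau/8)+8e^2 .
\]
Since $\Lambda^2\tau=c^2n^{3/2}$, the proposition follows.

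\smallskip\noindent\emph{The case {\rm(P)}.}
Take $\Lambda=n$ and $I=[0,\tau/2]$, where $\|\xi\|_4\le Cn$. Outside an event of probability $C/n$ we have $\Gamma\le n$. Call a quantity small if it is bounded on $I$ by $n^C\cO^\vartheta$, for some constants $C,\vartheta>0$.

The path $Q\alpha$ is Lipschitz in $H$, so $\|Q\alpha\|$ is small. By Lemma~\ref{lem:rough}, \eqref{eq:b1} and Lemma~\ref{lem:moves}, the finitely many coefficients of $\alpha$ below $m_0$ are small. Thus $\|\alpha\|_{-\varkappa}$ is small, and so is $\|\alpha\|$ by interpolation. The bound on $\dot u$ in \eqref{eq:b1} shows next that $F_{H_{i-j}}$ is small. A fixed number of applications of \eqref{eq:b3} shows that $F_{S_i}$ is small. One more gives the same for $\sup_{\|g\|\le1}|F_{[S_i,H_{Qg}]}|$.

The functions in Lemma~\ref{lem:inverse} satisfy $\|Q^{-1}h_i\|\le n^C$. Hence $\|\Pi_{\le\Lambda}\beta\|$ exceeds $\|\beta\|/8$ by at most a small quantity. Young's inequality gives $n^C\cO^\vartheta\le n^{C'n}\cO+n^{-2n}$, which proves \eqref{eq:cone}.

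\smallskip\noindent\emph{The case {\rm(S)}: expansion.}
Let $q_1,\dots,q_d$ be the images under $Q$ of the real basis modes with $|k|\le n^{2/\theta}$. Let $\sF(X)=(-\nu Aw-B(w,w),L_w\rho)$. Since $B(q_r,q_r)=0$,
\[
\sF\Bigl(X+\sum_rW^r(q_r,0)\Bigr)=\sum_au_a(W)\sF_a(X).
\]
The fields $\sF_a$ are $\sF$ itself, the constants $(\cS(q_r,q_{r'}),0)$, and the fields $\mathsf G_{q_r}$, where
\[
\mathsf G_h(X)=(-\nu Ah+H_hw,H_h\rho).
\]
With $[\mathsf U,\sV]=D\sV\,\mathsf U-D\mathsf U\,\sV$, define $\sV_{r,\emptyset}=(q_r,0)$ and $\sV_{r,Ia}=[\sF_a,\sV_{r,I}]$.

The mesh $s$ will be a fixed negative power of $n$. Outside an event of probability $e^{-c\sqrt n}$, we have $\|\zeta\|_{(1/2)}\le1$ on $[0,\tau]$. The part of $\zeta$ above frequency $n^{2/\theta}$ then has $(1/4)$ norm at most $e^{-n^2/4}$. For a grid point $t_0$, put $Y_t=X_t-(\zeta_t-\zeta_{t_0},0)$.

For $|I|\le n+1$, the components of $\sV_{r,I}(Y)$ are sums of at most $(Cn)^{n+1}$ expressions. Each is formed from the components of $Y$ and the $q_{r'}$ by $|I|$ applications of $A$ and $B$. One application costs a factor $Cn^{2/\theta}$ if $\sigma$ is lowered by $1/(16n)$. Thus $\|\sV_{r,I}(Y)\|_{(1/8)}\le n^{Cn}$. The same count applies to the terms containing the high part of $\zeta$. Since $-\dot\xi=D\sF(X)^*\xi$, the functions $g_{r,I}=\ip\xi{\sV_{r,I}(Y)}$ satisfy
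\[
|g_{r,I}|\le n^{Cn},\qquad\dot g_{r,I}=\sum_au_a(W-W_{t_0})\,g_{r,Ia}+O(n^{Cn}e^{-n^2/4}).
\]
Iterate this identity and rescale $[t_0,t_0+s]$ to $[0,1]$. If the rescaled Brownian motions are bounded by $n$, then for large $n$
\[
\ip{\alpha_{t_0+st}}{q_r}=\sum_{|I|\le n}s^{\deg I}g_{r,I}(t_0)\,\mathcal J_I(t)+O(n^{Cn}s^n),\qquad|I|\le\deg I\le2|I| .
\]

Truncating $\xi_{t_0}$ at frequency $n^{2/\theta}$ changes each $g_{r,I}(t_0)$ by at most $n^{Cn}e^{-n^2/8}$. The truncated coefficient vectors lie in an $\mathcal F_{t_0}$ measurable subspace of dimension at most $n^\kappa$, with $\kappa=\kappa(\theta)$. Apply Lemma~\ref{lem:poly} conditionally, for every $r$ and every grid point. Outside an event of probability $n^Ce^{-n}$,
\[
s^{2|I|}|g_{r,I}(t_0)|\le n^{C_2n}\bigl(s^{-1/2}\cO+s^n\bigr),
\]
where $C_2$ does not depend on the power chosen for $s$. Taking $s=n^{-2C_2-8}$ gives
\begin{equation}\label{eq:words}
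|\ip{\xi_{t_0}}{\sV_{r,I}(X_{t_0})}|\le n^{Cn}\cO+n^{-4n},\qquad|I|\le n/4 .
\end{equation}

\smallskip\noindent\emph{The case {\rm(S)}: spanning.}
Call a complex vector field available if it is a combination of the $\sV_{r,I}$ with $|I|\le C\Lambda$ and with coefficients of total modulus at most $C^\Lambda$. We have
\[
[\mathsf G_{e_k},(e_m,0)]=-c_k(m)(e_{m+k},0),\qquad[(e_m,0),\sF]=\mathsf G_{e_m}.
\]
For $k\in\cZ_0$, the nonzero values of $c_k$ are bounded away from zero. By Lemma~\ref{lem:moves}(ii), the fields $(e_m,0)$ and $\mathsf G_{e_m}$ are available for $|m|\le\Lambda+C$.

The first move of each chain is also a combination of the constant fields $\sF_a$. Hence each $\mathsf G_{e_m}$ lies in the Lie algebra generated by the $\sF_a$. That algebra therefore contains fixed fields $(b_i+S_iw,S_i\rho)$, with trigonometric polynomials $b_i$. By Jacobi's identity, their brackets with $\mathsf G_{h_i}$ are available. These brackets equal $([H_{h_i},S_i]w,[H_{h_i},S_i]\rho)$ up to available constant fields.

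By Lemma~\ref{lem:inverse}, every unit vector of $H\times H$ with frequencies at most $\Lambda$ is thus within $1/8$ of the value at $X_{t_0}$ of an available field. Choose $c$ so that $C\Lambda\le n/4$. Then \eqref{eq:words} implies \eqref{eq:cone}.\qed

\section{Coupling and proofs of the main results}

Both theorems rest on one device that turns a linearised control into a coupling. The control depends on the whole noise path. We make it piecewise constant, so that its cost in total variation is elementary.

\begin{lemma}\label{lem:shift}
For $r\ge1$ there is $C_r$ with the following property. Let $T,q\le1\le L$, let $E\subset\cH_T$ have dimension $m$, and suppose that $\|X\|\le r$ and $\|X'-X\|\le\delta\le q/(C_rL^2)$. Call $\zeta$ good if $\|\zeta\|_{\Omega_T}\le r$ and some $g\in E$ with $|g|\le L\delta$ satisfies
\[
\|D\Phi_T(X,\zeta)(X'-X,g)\|\le q\delta .
\]
There is a coupling $(\zeta,\zeta')$ of $\bP$ with itself, measurable in the data, such that outside an event of probability $C_rm^2L^2\delta/q$ one of the following holds:
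\begin{itemize}
\item $\|\Phi_T(X',\zeta')-\Phi_T(X,\zeta)\|\le4q\delta$;
\item $\zeta$ is not good and $\zeta'=\zeta$.
\end{itemize}
\end{lemma}

\begin{proof}
Write $\zeta=\zeta^\perp+x$, where $x\in E\cong\R^m$ is independent of $\zeta^\perp$ and has the standard Gaussian density $\varphi$. Divide $E$ into cubes of side $s=c_rq/(L\sqrt m)$. Fix a dense sequence in the ball $|g|\le L\delta$ of $E$.

Given $\zeta^\perp$, consider a cube whose central path has norm at most $r+1$. Select the first $g$ in the sequence for which the linearised error at the centre is less than $2q\delta$, if there is one. Put $u=g$ on the cubes with a selection, and $u=0$ elsewhere. For small $c_r$, the bound on $D^2\Phi_T$ shows that the linearised error varies by at most $q\delta/2$ in such a cube. So every good path lies in a cube with a selection. On those cubes Taylor's formula gives $\|\Phi_T(X',\zeta+u)-\Phi_T(X,\zeta)\|\le4q\delta$.

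The density of $x+u$ is obtained by translating each piece $\mathbf 1_{\mathsf C}\varphi$ by at most $L\delta$. Its $L^1$ distance from $\varphi$ is at most
\[
L\delta\sum_{\mathsf C}|\nabla(\mathbf 1_{\mathsf C}\varphi)|(\R^m)\le L\delta\bigl(\sqrt m+2m(1+1/s)\bigr).
\]
Couple $\zeta+u$ maximally with a path $\zeta'$ of law $\bP$.
\end{proof}

\subsection{Proof of Theorem~\ref{thm:A}}
\emph{Existence and time averages.}
This step uses only (H$_0$). The function $\cV=\|w\|_1^2+N(\rho)$ has compact sublevel sets in $\mathsf X$. Put
\[
Y_n=1+\cV(z_n)+\int_n^{n+1}\cV(z_t)\dd t .
\]
Theorem~\ref{thm:reset} and \eqref{eq:moments} give $\bE[Y_n^p\mid\mathcal F_{n-1}]\le C_p(1+\|w_{n-1}\|)^{C_p}$ for $n\ge1$. There is a constant $B_*$ such that, from every initial state,
\begin{equation}\label{eq:lln}
\limsup_{t\to\infty}\bE\cV(z_t)\le B_*,\qquad\limsup_{n\to\infty}\frac1n\sum_{j=1}^nY_j^2\le B_*\quad\text{a.s.}
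\end{equation}
For the second bound, the drift inequality in \eqref{eq:moments} and the strong law for martingale differences of bounded variance control the averages of $(1+\|w_j\|^2)^p$. The same law applies to $Y_j^2-\bE[Y_j^2\mid\mathcal F_{j-1}]$, which is a sum of two such differences. By the Krylov--Bogoliubov argument, every nonempty closed invariant subset of $\mathsf X$ carries an invariant probability measure.

\emph{Local coupling.}
Start $z_n$ at $z_*$ and $z_n'$ at a nearby point, and let $\delta_n$ be their distance. Before each step, choose unit representatives of the directions that realise this distance. Suppose first that the noises agree on $[n,n+1]$. Then $r=w'-w$ solves $\dot r=L_wr-B(r,r)$, and $\rho'-\rho$ solves the linear equation with coefficient $w'$ and source $H_r\rho$. Since $\ip{B(r,r)}r=0$, the estimates \eqref{eq:energy} and \eqref{eq:N} give
\[
\delta_{n+1}\le e^{C_0Y_n}\delta_n
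\]
whenever the right side is at most one. After enlarging $C_0$, the first alternative of Lemma~\ref{lem:shift} gives $\delta_{n+1}\le qe^{C_0Y_n}\delta_n$. Fix $q$ with $C_0B_*+\frac14\log q\le-2$, and put $\cK=\{\cV\le2B_*\}$.

Let $E_m$ be increasing $m$ dimensional subspaces with dense union in $\cH_1$. Let $G_m(X)$ be the set of paths with $\|\zeta\|_{\Omega_1}<m$ and
\[
\sup_{\|\eta\|\le1}\ \inf_{g\in E_m,\,|g|\le m}\|D\Phi_1(X,\zeta)(\eta,g)\|<q .
\]
This condition is open in $(X,\zeta)$ and does not depend on the sign of $\rho$. By Proposition~\ref{prop:dense} and the compactness of $D_X\Phi_1$, we have $\bP(G_m(X))\uparrow1$. Hence a single $m$ gives $\bP(G_m(X))>1/2$ for all unit representatives $X$ of points of $\cK$.

Use Lemma~\ref{lem:shift} when $z_n\in\cK$ and $\delta_n$ is below its threshold $\delta_*\le1$. Otherwise use equal noises. Let $I_n$ indicate that $z_n\in\cK$ and that the noise on $[n,n+1]$ belongs to the corresponding set $G_m$. By \eqref{eq:lln} and the martingale strong law, $\liminf n^{-1}\sum_{j<n}I_j\ge1/4$. Therefore
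\[
\Xi=\sup_{n\ge0}\ \exp\Bigl(n+C_0\sum_{j\le n}Y_j\Bigr)\,q^{\sum_{j<n}I_j}
\]
is almost surely finite. It depends only on the first trajectory.

Suppose that $\Xi\le\Xi_0$ and $\Xi_0\delta_0\le\delta_*$. By induction, $e^{C_0Y_n}\delta_n\le\Xi_0e^{-n}\delta_0$ until an exceptional event of Lemma~\ref{lem:shift} occurs. At step $n$, that event has conditional probability at most $C\delta_n$. Thus
\begin{equation}\label{eq:local}
\bP\{\delta_n\not\to0\}\le\bP\{\Xi>\Xi_0\}+C\Xi_0\delta_0 .
\end{equation}
The right side is arbitrarily small if we take $\Xi_0$ large and then $\delta_0$ small.

\emph{Convergence.}
We use the lower bound technique of \cite{LS}. For bounded Lipschitz $\psi$, put
\[
\Delta=\sup_{z,z'}\limsup_n|P_n\psi(z)-P_n\psi(z')| .
\]
Given $\epsilon>0$, \eqref{eq:local} provides a ball $U$ around $z_*$ such that the upper limit is at most $\epsilon$ for $z,z'\in U$. By \eqref{eq:lln} and Proposition~\ref{prop:access}, there is $p>0$ such that every $z$ satisfies $P_n(z,U)\ge p$ for all large $n$. Split off mass $p$ supported in $U$ from both laws. Fatou's lemma gives $\Delta\le p\epsilon+(1-p)\Delta$, so $\Delta=0$.

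It follows that $P_n(z,\cdot)$ converges to any given invariant measure, which is therefore unique. The convergence extends to real times because $(s,z)\mapsto P_s\psi(z)$ is continuous.

\emph{Necessity.}
If (H$_0$) fails, the forced frequencies lie on one line or one circle. On the space of functions with spectrum in that set, $\cS$ vanishes identically. There $w$ is an Ornstein--Uhlenbeck process, with an invariant law $\mu_0$. For any nonzero lattice point $k$ of the set, both $\mu_0\otimes\delta_{[\cos k\cdot x]}$ and $\mu_0\otimes\delta_{[\sin k\cdot x]}$ are invariant.

If (H$_0$) holds but (H) fails, then $\cZ$ generates a proper sublattice. Let $H'$ be the space of functions with spectrum in it. The closed sets $H'\times\PP(H')$ and $H'\times\PP(H'^{\perp})$ are nonempty, disjoint and invariant. By the first step, each carries an invariant measure.\qed

\subsection{Proof of Theorem~\ref{thm:B}}
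We first make the controls finite dimensional. In Proposition~\ref{prop:obs}, the path $Q\alpha$ is bounded in $H^4$ and Lipschitz in $H$, with constants $C\|\xi_\tau\|$. Put $\Lambda'=n^{(C_1+2)n}$. Project $Q\alpha$ onto step functions with mesh comparable to $1/\Lambda'$ and frequencies at most $\Lambda'$. This changes $\cO$ by at most $C\|\xi_\tau\|/\Lambda'$. So the inequality holds for the projected observation, with $L=n^{C_1n}$ and with $q=2n^{-n}$ in place of $n^{-n}$.

Let $E\subset\cH_\tau$ be the corresponding space of paths $\int Qg$. Its dimension is at most $n^{Cn}$. By \eqref{eq:dual} and the separation theorem for closed convex sets, every $\eta$ admits $g\in E$ with
\[
|g|\le L\|\eta\|,\qquad\|D\Phi_\tau(X_0,\zeta)(\eta,g)\|\le q\|\eta\| .
\]
Lemma~\ref{lem:shift} now provides $C_3$ with the following property. If $X_0\in\cU$ and $\|X_0'-X_0\|\le n^{-C_3n}$, the noises can be coupled so that, outside an event of probability $C/n$, either $X$ leaves $\cU$ or
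\[
\|X'_\tau-X_\tau\|\le8n^{-(C_3+1)n}.
\]
For large $n$ this is at most $\tilde n^{-C_3\tilde n}$, where $\tilde n=\lceil(1+\frac1{2C_3})n\rceil$.

Start from $X_0=X_*$ and iterate with $n_{j+1}=\tilde n_j$, using equal noises after any failure. The $n_j$ grow geometrically. So $t_\infty=\sum n_j^{-1/2}$ and $\sum1/n_j$ tend to zero as $n_0\to\infty$. By \eqref{eq:stay}, for large $n_0$ we have $t_\infty\le1$, and every step succeeds with probability at least $3/4$ in total. Both concatenated noises have the correct law, so both trajectories are continuous. On the event of success they coincide at time $t_\infty$. Hence there is a ball $U$ around $z_*$ such that
\[
\|P_1(z,\cdot)-P_1(z',\cdot)\|_{\rm TV}\le1/2\qquad\text{for }z,z'\in U,
\]
where the total variation distance is normalised to be at most one.

Fix $r$. By Theorem~\ref{thm:reset} and \eqref{eq:moments}, all states with $\|w\|\le r$ enter one compact set at time one with probability at least $1/2$. With Proposition~\ref{prop:access}, this gives $n$ and $p>0$ such that
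\[
\|P_n(z,\cdot)-P_n(z',\cdot)\|_{\rm TV}\le1-p\qquad\text{whenever }\|w\|,\|w'\|\le r .
\]
So every sublevel set of the Lyapunov function $1+\|w\|^2$ is small. Harris' theorem, in the form \cite[Theorem 1.5]{HMS}, turns this property and the drift bound \eqref{eq:moments} into the stated estimate.\qed

\subsection{Proof of Corollary~\ref{cor:FK}}
Let $\zeta^n$ be the noise increment on $[n,n+1]$. The chain $(z_n,\zeta^n)$ is Feller, and its only invariant law is $\widehat\mu\otimes\bP$. Its empirical measures are almost surely tight by \eqref{eq:lln}. Their limit points are invariant by the martingale strong law, so they converge to $\widehat\mu\otimes\bP$.

The increment $\log(\|\rho_{n+1}\|/\|\rho_n\|)$ is a continuous function of $(z_n,\zeta^n)$, and its modulus is at most $CY_n$ by \eqref{eq:N}. Thus \eqref{eq:lln} gives uniform integrability, and $n^{-1}\log\|\rho_n\|$ converges to the stationary mean of the increment. Now
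\[
\tfrac{\mathrm d}{\mathrm dt}\log\|\rho\|=-\nu\|\pi\|_1^2+\ip w{B(\pi,\pi)} .
\]
The right side is bounded in modulus by $C\cV$, and $\int\cV\dd\widehat\mu\le B_*$. So the stationary mean is the stated integral, and it is finite.

For the operator norm, note that $U_1$ maps $H$ into $H^2$ and is therefore Hilbert--Schmidt. Let $\eta$ be a spatial white noise independent of $W$. Then $U_1\eta$ is a nonzero vector of $H$ that is independent of the future noise, so $U_n\eta$ grows at the same rate. Pairing with a top singular vector gives $\|U_n\eta\|\ge|g_n|\,\|U_n\|$, where $g_n$ is standard normal. By the Borel--Cantelli lemma, $|g_n|\ge n^{-2}$ eventually. Together with $\|\rho_n\|\le\|U_n\|\|\rho_0\|$, this shows that $\|U_n\|$ has the same rate. Both limits extend to real times because $Y_n=O(\sqrt n)$.\qed

\begin{thebibliography}{99}

\bibitem{AS} A. Agrachev and A. Sarychev, \emph{Navier--Stokes equations: controllability by means of low modes forcing}, J. Math. Fluid Mech. 7 (2005).

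\bibitem{BPS} J. Bedrossian and S. Punshon-Smith, \emph{Chaos in stochastic 2d Galerkin--Navier--Stokes}, Comm. Math. Phys. 405 (2024).

\bibitem{CW} A. Carbery and J. Wright, \emph{Distributional and $L^q$ norm inequalities for polynomials over convex bodies in $\R^n$}, Math. Res. Lett. 8 (2001).

\bibitem{GHM} N. Glatt-Holtz, D. Herzog and J. Mattingly, \emph{Scaling and saturation in infinite-dimensional control problems with applications to stochastic partial differential equations}, arXiv:1706.01997.

\bibitem{HM} M. Hairer and J. Mattingly, \emph{Ergodicity of the 2D Navier--Stokes equations with degenerate stochastic forcing}, Ann. of Math. 164 (2006).

\bibitem{HMS} M. Hairer, J. Mattingly and M. Scheutzow, \emph{Asymptotic coupling and a general form of Harris' theorem with applications to stochastic delay equations}, Probab. Theory Related Fields 149 (2011).

\bibitem{HPRY} M. Hairer, S. Punshon-Smith, T. Rosati and J. Yi, \emph{Lower bounds on the top Lyapunov exponent for linear PDEs driven by the 2D stochastic Navier--Stokes equations}, arXiv:2411.10419.

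\bibitem{HS} M. Hairer and D. Stacy, \emph{Asymptotics of Lyapunov exponents and phase transitions for fluids with degenerate forcing}, arXiv:2607.05097.

\bibitem{KNS} S. Kuksin, V. Nersesyan and A. Shirikyan, \emph{Exponential mixing for a class of dissipative PDEs with bounded degenerate noise}, Geom. Funct. Anal. 30 (2020).

\bibitem{KS} S. Kuksin and A. Shirikyan, \emph{Mathematics of Two-Dimensional Turbulence}, Cambridge University Press, 2012.

\bibitem{LS} A. Lasota and T. Szarek, \emph{Lower bound technique in the theory of a stochastic differential equation}, J. Differential Equations 231 (2006).

\bibitem{LR} G. Lebeau and L. Robbiano, \emph{Contr\^ole exact de l'\'equation de la chaleur}, Comm. Partial Differential Equations 20 (1995).

\bibitem{Le} B. Ya. Levin, \emph{Distribution of Zeros of Entire Functions}, American Mathematical Society, 1980.

\bibitem{LLL} Z. Lian, R. Liu and K. Lu, \emph{Unique ergodicity for the projective process of the 2D Navier--Stokes equation with nondegenerate noise}, arXiv:2608.18075.

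\bibitem{LX} Z. Liu and S. Xiang, \emph{Asymptotic strong Feller and weak observability inequality}, arXiv:2607.17177.

\bibitem{MP} J. Mattingly and \'E. Pardoux, \emph{Malliavin calculus for the stochastic 2D Navier--Stokes equation}, Comm. Pure Appl. Math. 59 (2006).

\bibitem{PSR} S. Punshon-Smith and T. Rosati, \emph{Unique ergodicity of projective cocycles over the 2D stochastic Navier--Stokes equations}, arXiv:2609.01697.

\bibitem{St} D. Stacy, \emph{Lyapunov exponents for passive scalars in white-in-time flows}, arXiv:2609.26588.

\bibitem{SA} \emph{Strange attractors in 2D stochastic Navier--Stokes equations. Part II: positivity of the top Lyapunov exponent}, arXiv:2612.39534.

\end{thebibliography}

\end{document}
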